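\documentclass[a4paper,10pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{Theorem}{Theorem}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Conjecture}{Conjecture}
\newtheorem{Definition}{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Cx}{\mathbb{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\tr}{tr}
\let\Re\relax\DeclareMathOperator{\Re}{Re}
\let\Im\relax\DeclareMathOperator{\Im}{Im}

\title{The Codesido--Grassi--Mari\~no conjecture\\ for the mirror curves of $Y^{N,m}$}
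\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the higher-genus topological string/spectral theory conjecture of Codesido, Grassi and Mari\~no for the toric Calabi--Yau threefolds $Y^{N,m}$, $0\le m<N$, whose mirror curves have genus $N-1$.
The conjecture expresses the generalised Fredholm determinant of the quantised curve as a lattice sum built from refined BPS invariants.
We show that this sum converges at large radius and equals the determinant, for every $\hbar>0$ and every positive mass parameter.
The proof writes the variation of the determinant as an integral involving quantum dilogarithms.
The integrand splits into total differences for the shifts by $i\hbar$ and $2\pi i$, which produce the unrefined and the Nekrasov--Shatashvili free energy respectively.
\end{abstract}

\tableofcontents

\section{Introduction}

The mirror curve of a toric Calabi--Yau threefold is cut out by a Laurent polynomial in two variables.
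Replacing the variables by a $q$-commuting pair turns it into a difference operator on $L^2(\R)$.
The topological string/spectral theory correspondence predicts an exact formula for the Fredholm determinant of this operator.
It was proposed by Grassi, Hatsuda and Mari\~no~\cite{GHM} in genus one, and by Codesido, Grassi and Mari\~no~\cite{CGM} in arbitrary genus.
We prove the conjecture of~\cite{CGM} for the threefolds $Y^{N,m}$ with $0\le m<N$, a family in which every positive genus occurs.

Our use of contour shifts parallels the work of Andersen and Malus\`a~\cite{AM} on the AJ-conjecture for the Teichm\"uller TQFT.
They study an integral of quantum dilogarithms through the difference equations of its integrand, on contours bent around the poles so that imaginary shifts can be undone.
We bring the logarithmic derivative of the determinant into a similar form, on a contour adapted to two shifts.
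One part of the integrand is a total difference for the shift by $i\hbar$, and its residues add up to the unrefined topological string.
The rest is a total difference for the shift by $2\pi i$, and gives the Nekrasov--Shatashvili term.

We now describe the two sides of the correspondence.

\subsection{Quantised mirror curves}

Fix integers $N\ge2$ and $0\le m<N$, a number $\hbar>0$, and a mass parameter $e^M$ with $M\in\R$.
With $p=-i\hbar\,d/dx$, the quantised mirror curve of $Y^{N,m}$ is
\begin{equation}\label{eq:O}
O_\kappa=e^{p}+e^{-p}+W(x),\qquad W(x)=e^{M+mx/2}\sum_{i=0}^{N}\kappa_i\,e^{(N/2-i)x},
\end{equation}
where $\kappa_0=\kappa_N=1$ and $\kappa=(\kappa_1,\dots,\kappa_{N-1})$ are the moduli.
At $\kappa=0$ the sum of quadratic forms defines a positive self-adjoint operator $O_0$.
The generalised spectral determinant is the entire function
\[
\Xi(\kappa)=\det\bigl(1+O_0^{-1/2}(O_\kappa-O_0)O_0^{-1/2}\bigr).
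\]
It depends only on the pair of quadratic forms.
It is therefore unchanged when the curve is multiplied by a monomial or put in other symplectic coordinates, as is done in~\cite{CGM}.

Trace-class properties of such operators were established by Kashaev--Mari\~no~\cite{KM} and Laptev--Schimmer--Takhtajan~\cite{LST}.

\subsection{The grand potential and the conjecture}

Let $a=(a_1,\dots,a_N)\in\Cx^N$ have sum zero, and write $a_{\alpha\alpha'}=a_\alpha-a_{\alpha'}$ and
\[
\vartheta_\alpha=2M+ma_\alpha+\sum_{\alpha'<\alpha}a_{\alpha'\alpha}+\sum_{\alpha'>\alpha}a_{\alpha\alpha'} .
\]
The K\"ahler moduli are $t_i=a_i-a_{i+1}$ for $i<N$, and $t_N=\vartheta_{\lceil (N+m)/2\rceil}$.
Since $\vartheta_\alpha-\vartheta_{\alpha+1}=(N+m-2\alpha)t_\alpha$, every $\vartheta_\alpha-t_N$ is a non-negative integral combination of $t_1,\dots,t_{N-1}$.
The large radius region is
\[
\cD_R=\{(a,M):\ M\in\R,\ \Re t_i>R\text{ for }1\le i\le N\}.
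\]
On it, $a$ is related to $\mu_i=\log\kappa_i$ by the quantum mirror map (\S\ref{sec:mirror}).
Shifts of $\mu$ by $2\pi i\Z^{N-1}$ correspond to shifts of $a$ by $2\pi i\Lambda$, where $\Lambda=\{\bn\in\Z^N:\sum n_\alpha=0\}$.

Put $[x]=2\sinh(x/2)$. The refined free energy has the form
\begin{equation}\label{eq:ref}
F(t;\eps_1,\eps_2)=\sum_{\beta\in\Z_{\ge0}^N\setminus0}\ \sum_{w\ge1}\frac{\Omega_\beta(w\eps_1,w\eps_2)}{w\,[w\eps_1][w\eps_2]}\,e^{-w\beta\cdot t},
\end{equation}
where the $\Omega_\beta$ encode the refined BPS invariants (\S\ref{sec:nek}).
Set
\[
F_{\rm NS}(t,\hbar)=\lim_{\eps_2\to0}i\eps_2F(t;i\hbar,\eps_2),\qquad F_{\rm top}(t,g_s)=F(t;ig_s,-ig_s),
\]
and let $B=(0,\dots,0,N+m)$ be the $B$-field.
In the conventions of~\cite{GG}, the grand potential without its constant term is
\begin{gather}
J=J_{\rm pol}+\frac1{2\pi}\bigl(t\cdot\partial_t+\hbar\partial_\hbar-1\bigr)F_{\rm NS}(t,\hbar)+F_{\rm top}\Bigl(\frac{2\pi t}{\hbar}+\pi iB,\frac{4\pi^2}{\hbar}\Bigr),\label{eq:J}\\
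J_{\rm pol}=\frac1{12\pi\hbar}\Bigl(\sum_{\alpha<\alpha'}a_{\alpha\alpha'}^3+\sum_\alpha(6Ma_\alpha^2+ma_\alpha^3)\Bigr)+\Bigl(\frac{\pi}{6\hbar}-\frac{\hbar}{24\pi}\Bigr)\sum_{\alpha<\alpha'}a_{\alpha\alpha'}.\notag
\end{gather}

The terms of both series in~\eqref{eq:J} have poles at rational values of $\hbar/2\pi$.
These cancel by the mechanism of Hatsuda--Moriyama--Okuyama~\cite{HMO}, but convergence still has to be proved.
Call $\hbar$ \emph{Diophantine} if there are $c,s>0$ such that $|2\pi j+\hbar k|\ge c(|j|+|k|)^{-s}$ for all non-zero $(j,k)\in\Z^2$.
Almost every $\hbar$ has this property.

\begin{Theorem}[See Section~\ref{sec:conv}]\label{thm:conv}
For every compact interval $I\subset(0,\infty)$ there is an $R$ with the following properties.
For Diophantine $\hbar\in I$, the series~\eqref{eq:J} converges absolutely on $\cD_R$.
The contribution $J_\beta$ of each class $\beta$ extends continuously to all $\hbar\in I$.
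The series
\[
J=J_{\rm pol}+\sum_\beta J_\beta\qquad\text{and}\qquad\Sigma(a,M)=\sum_{\bn\in\Lambda}\exp J(a+2\pi i\bn,M)
\]
converge locally uniformly on $\cD_R\times I$, and are analytic in $(a,M)$.
\end{Theorem}

\begin{Conjecture}[Codesido--Grassi--Mari\~no, for $Y^{N,m}$]\label{conj}
For every $\hbar>0$ there are an $R$ and a function $A(M,\hbar)$ such that
\[
\Xi(\kappa)=e^{A(M,\hbar)}\sum_{\bn\in\Lambda}\exp J(a+2\pi i\bn,M)\qquad\text{on }\cD_R .
\]
\end{Conjecture}

Every real $M$ occurs in $\cD_R$.
The formula therefore determines $\Xi$ for all masses, with $A$ fixed by $\Xi(0)=1$.
In particular, $\Sigma=0$ is an exact quantisation condition for $O_\kappa$ on $\cD_R$.

The higher-genus conjecture has been tested in~\cite{CGM,CGuM}.
Grassi--Gu~\cite{GG} used the blowup equations to show that, for $Y^{N,m}$, it is compatible with the conjectural spectrum of the associated cluster integrable system.
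Four-dimensional limits of the correspondence are treated by Bonelli--Grassi--Tanzini~\cite{BGT}, Gavrylenko--Grassi--Hao~\cite{GGH} and Baerman--Grassi--Ravazzini~\cite{BGR}.
We know of no earlier proof of the conjecture itself for any curve of genus at least two.

\begin{Theorem}\label{thm:main}
Conjecture~\ref{conj} holds for all $N\ge2$ and $0\le m<N$.
\end{Theorem}

We do not treat other toric threefolds, including the borderline case $m=N$, and we give no closed formula for $A$.

The proof starts from two solutions $Q_\pm$ of the Baxter equation attached to~\eqref{eq:O}.
They are of the kind used for Toda chains by Kozlowski--Teschner~\cite{KT} and Babelon--Kozlowski--Pasquier~\cite{BKP}, and we obtain them from instanton counting as in~\cite{NPS,Nek}.
For real $\hbar$ their poles are dense on $N$ vertical lines.
We remove the poles by solving a discrete Riemann--Hilbert problem in the sense of Borodin~\cite{Bor}, and this yields the Green function of $O_\kappa$.
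The determinant of that problem expands into Nekrasov functions, as do the determinants of Gavrylenko--Lisovyy~\cite{GL} and Gavrylenko~\cite{Gav}.
All of this is done for Diophantine $\hbar$ and large $M$; Theorem~\ref{thm:conv} then removes both restrictions.

\subsection*{Structure of the paper}

Section~\ref{sec:background} collects background on the quantum dilogarithm, the Nekrasov function, the mirror map and the determinant.
In Section~\ref{sec:formal} we construct $Q_\pm$ as formal series and evaluate the integral which gives the Nekrasov--Shatashvili term.
Section~\ref{sec:conv} proves Theorem~\ref{thm:conv}, and Section~\ref{sec:det} proves Theorem~\ref{thm:main}.

\section{General background}\label{sec:background}

We use the notation
\[
h=i\hbar,\quad \omega=2\pi i,\quad q=e^h,\quad z=e^{-2M},\quad \nabla f(x)=f(x)-f(x-h).
\]
We write $f(\pm\infty)$ for limits as $\Re x\to\pm\infty$, and $|\beta|=\sum\beta_i$.
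The letter $C$ denotes a constant which may change from line to line.

\subsection{The quantum dilogarithm}

Up to a Gaussian factor, Faddeev's quantum dilogarithm is the meromorphic function
\[
S(x)=\exp\Bigl(-i\int_0^\infty\Bigl(\frac{\sin 2xu}{2\sinh \hbar u\,\sinh2\pi u}-\frac{x}{2\pi\hbar u}\Bigr)\frac{du}u\Bigr),
\]
see~\cite{Rui}. It satisfies $S(x)S(-x)=1$ and
\[
\frac{S(x-h/2)}{S(x+h/2)}=2\cosh\frac x2,\qquad \frac{S(x-\omega/2)}{S(x+\omega/2)}=2\cosh\frac{\pi x}\hbar .
\]
Its poles are the points $j\omega+kh$ with $j,k\in\frac12+\Z_{\ge0}$, and they are simple if $\hbar/2\pi$ is irrational.
For Diophantine $\hbar$ and $\Re x>0$, evaluating the integral by residues gives
\begin{equation}\label{eq:Sser}
-i\log S(x)=\frac{x^2}{4\hbar}+\frac{\hbar^2+4\pi^2}{48\hbar}+\sum_{w\ge1}\frac{(-1)^w}{2w}\Bigl(\frac{e^{-wx}}{\sin(w\hbar/2)}+\frac{e^{-2\pi wx/\hbar}}{\sin(2\pi^2w/\hbar)}\Bigr).
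\end{equation}
The same evaluation shows that $\hbar$-derivatives may be taken term by term.

Define
\begin{gather*}
W_0(x)=e^{M+mx/2}\prod_\alpha2\cosh\frac{x-a_\alpha}2,\qquad
P(x)=e^{\frac{2\pi}\hbar(M+mx/2)}\prod_\alpha2\sinh\frac{\pi(x-a_\alpha)}\hbar,\\
E(x)=e^{i(Mx+mx^2/4)/\hbar}\prod_\alpha S(x-a_\alpha),\qquad E_\pm(x)=E(x\pm h/2)^{\pm1},\qquad\rho=E_+/E_- .
\end{gather*}
The difference equations of $S$ give
\begin{equation}\label{eq:E}
E_\pm(x\mp h)=W_0(x)E_\pm(x),\qquad E_+E_-=W_0^{-1},\qquad \rho(x-\omega)=P(x-\tfrac\omega2)^2\rho(x).
\end{equation}
For real $a$ and $\theta$ we have
\begin{equation}\label{eq:growth}
|E_\pm(x+\theta h)|\asymp W_0(x)^{\mp\theta-1/2}\qquad(x\in\R,\ |x|\to\infty).
\end{equation}

All singularities below lie at the \emph{lattice points}
\[
x_{\alpha,j,k}=a_\alpha+j\omega+kh,\qquad j\in\Z+\tfrac12,\quad k\in\Z .
\]
Those with given $(\alpha,j)$ form a \emph{row}.
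The poles of $E_\pm$ are the points with $\pm j>0$, $\pm k\ge0$, and its zeros are those with $\pm j<0$, $\pm k<0$.

\subsection{The Nekrasov function}\label{sec:nek}

Let $\lambda$ be an $N$-tuple of partitions, and put $\eps=\eps_1+\eps_2$.
The box $(i,j)$ of $\lambda^\alpha$ has content $c=a_\alpha+(i-1)\eps_1+(j-1)\eps_2$.
Define
\begin{gather*}
\mathsf A=\sum_\alpha e^{a_\alpha},\qquad \mathsf K=\sum_{\square\in\lambda}e^{c},\qquad
\mathsf T_\lambda=\mathsf A\mathsf K^*+e^\eps\mathsf A^*\mathsf K-(1-e^{\eps_1})(1-e^{\eps_2})\mathsf K\mathsf K^*,\\
Z(a,z;\eps_1,\eps_2)=\sum_\lambda Z_\lambda,\qquad Z_\lambda=\prod_{\square\in\lambda}(-1)^mz\,e^{-m(c+\eps/2)}\prod_{e^y\in\mathsf T_\lambda}\frac1{[y]},
\end{gather*}
where $*$ changes the sign of all exponents.
The character $\mathsf T_\lambda$ is that of the tangent space to the moduli of framed sheaves at $\lambda$.

The series $Z$ is the instanton part of the refined partition function of $Y^{N,m}$, see~\cite{IKP,GG}.
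Thus the terms of~\eqref{eq:ref} with $\beta_N>0$ are defined by requiring their sum to be $\log Z$.
The remaining classes are those with $\beta\cdot t=a_{\alpha\alpha'}$, $\alpha<\alpha'$, for which $\Omega_\beta=-2\cosh(\eps/2)$.
We write $\langle f\rangle=Z^{-1}\sum Z_\lambda f_\lambda$ and
\[
\cF=\lim_{\eps_2\to0}\eps_2\log Z(a,z;h,\eps_2),\qquad
\Pi_\lambda(x)=\prod_{\square\in\lambda}\frac{\cosh\frac12(x-c-\eps_2)}{\cosh\frac12(x-c)} .
\]

\begin{Lemma}\label{lem:pleth}
\textup{(i)} Each $\Omega_\beta$ is a symmetric Laurent polynomial in $e^{\eps_1/2},e^{\eps_2/2}$ of degree $O(|\beta|^2)$, and $\Omega_\beta(\eps_1+\omega,\eps_2)=-(-1)^{B\cdot\beta}\Omega_\beta(\eps_1,\eps_2)$.

\textup{(ii)} Order by order in $z$, the average of a product of factors $\Pi(x_l)^{\pm1}$ has a limit as $\eps_2\to0$, equal to $\prod_l(\lim\langle\Pi(x_l)\rangle)^{\pm1}$.
\end{Lemma}

\begin{proof}
We use~\cite[Lemma 5.3.4]{Oko}.
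It states that, for a factorisable sequence of equivariant sheaves on the symmetric powers of a scheme $X$, the generating series of Euler characteristics is the plethystic exponential of $\chi(X,\mathcal G)$ for some series $\mathcal G$ of equivariant $K$-classes on $X$.

The term $Z_\lambda$ is $\prod_\alpha e^{-\vartheta_\alpha|\lambda^\alpha|}$ times a power series in $e^{-t_1},\dots,e^{-t_{N-1}}$.
Expanded in this way, $Z$ is the localisation formula for a series of Euler characteristics on $\prod_\alpha\operatorname{Hilb}^{n_\alpha}(\Cx^2)$, with counting variable $ze^{-(N+m)\eps/2}$.
The classes involved are products of symmetric powers and determinant lines of the tautological bundle, of summands of the normal bundle in the moduli of framed sheaves, and of their duals.
Each determinant line carries the sign $(-1)^{\rm rank}$ of an exterior algebra; this is the role of $(-1)^m$ in $Z_\lambda$.
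These bundles are additive for subschemes with disjoint supports.
The push-forwards to the symmetric powers of $\Cx^2$ therefore form a factorisable sequence.

Since $(1-e^{\eps_1})(1-e^{\eps_2})\chi(\Cx^2,\mathcal G)$ has Laurent polynomial coefficients, we obtain polynomiality and parity.
Symmetry comes from transposing partitions.
The coefficient of $e^{-\beta\cdot t}$ in $Z_\lambda$ is a sum of products of $O(|\beta|)$ factors of degree $O(|\beta|)$ in $e^{\pm\eps_i}$.
The resulting degree bound passes to the logarithm, which proves (i).

The same argument applies after inserting factors $\prod_\square(1+y_le^{c})^{\pm1}$, which are exterior and symmetric algebras of the tautological bundle.
So $\eps_2$ times the logarithm of the modified sum is regular at $\eps_2=0$.
The factor $\Pi(x)$ is the quotient of the insertions at $y=e^{\eps_2-x}$ and $y=e^{-x}$, together with $z\mapsto ze^{-\eps_2/2}$.
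Hence the logarithm of the average in (ii) tends to a first derivative, which is additive in the factors.
This proves (ii) for expansions in the $e^{-x_l}$.
At each order in $z$ the average is rational in these variables, with a denominator that converges as $\eps_2\to0$, and (ii) follows.
\end{proof}

The next statement is Nekrasov's $qq$-character identity~\cite{Nek}. We include the proof to fix signs.

\begin{Lemma}\label{lem:qq}
If $Y_\lambda(x)=W_0(x)\Pi_\lambda(x)/\Pi_\lambda(x-\eps_1)$, then $\langle Y(x+\eps)+Y(x)^{-1}\rangle$ has no poles in $x$.
\end{Lemma}

\begin{proof}
Let $\mathsf D_\lambda=\mathsf A-(1-e^{\eps_1})(1-e^{\eps_2})\mathsf K$.
This is the sum of $e^c$ over the addable boxes minus the sum of $e^{c+\eps}$ over the removable ones, and $Y_\lambda=e^{M+mx/2}\prod_{e^y\in\mathsf D_\lambda}2\cosh\frac{x-y}2$.
Adding a box of content $c$ changes $\mathsf T_\lambda$ by $e^{-c}\mathsf D_\lambda+e^{c+\eps}\mathsf D_{\lambda+\square}^*$. Hence
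\[
Z_\lambda/Z_{\lambda+\square}=-\lim_{x\to c+\pi i}Y_\lambda(x)\,Y_{\lambda+\square}(x+\eps),
\]
so the poles of $Z_\lambda/Y_\lambda(x)$ and $Z_{\lambda+\square}Y_{\lambda+\square}(x+\eps)$ at $c+\pi i$ cancel.
\end{proof}

We also need the blowup equation of Nakajima--Yoshioka.
It is \cite[Theorem~2.4]{NY05} for $m=0$; for general $m$ it was conjectured in~\cite{GNY} and proved in \cite[Theorem~2.11]{NY11}.
If $\sigma\in\{0,\frac12\}$ is congruent to $(N+m)/2$ modulo $\Z$, then
\begin{multline}\label{eq:blowup}
Z(a,z;\eps_1,\eps_2)=\sum_{\bn\in\Lambda}z^{|\bn|^2/2}\,b_\bn\;Z(a+\eps_1\bn,e^{\sigma\eps_1}z;\eps_1,\eps_2-\eps_1)\\
\times Z(a+\eps_2\bn,e^{\sigma\eps_2}z;\eps_1-\eps_2,\eps_2).
\end{multline}
Here $b_0=1$. Up to sign, $b_\bn$ is the exponential of a real linear form in $(a,\eps_1,\eps_2)$ whose $a$-coefficients are $O(|\bn|^2)$, divided by $O(|\bn|^2)$ factors $[a_{\alpha\alpha'}+k\eps_1+l\eps_2]$ with $\alpha\ne\alpha'$ and $k,l\in\Z$.

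\subsection{The quantum mirror map}\label{sec:mirror}

Let $(b,M)\in\cD_R$ with $R$ large, and put $\mu_i=\log\kappa_i=b_1+\dots+b_i$.
Let $L_i$ be the vertical line through $\frac12(b_i+b_{i+1})$, and let $L_0$ and $L_N$ pass through $b_1+R/2$ and $b_N-R/2$.
On $L_i$, the $i$-th term $V_i$ of $W$ satisfies $|V_i|\ge e^{R/2}$ and $W/V_i=1+O(e^{-R/2})$.
The continued fractions
\[
\cY_\pm(x)=W(x)-1/\cY_\pm(x\pm h)
\]
therefore converge near $L_i$, and $\cY_\pm/V_i=1+O(e^{-R/2})$ is $\omega$-periodic.
The quantum mirror map~\cite{ACDKV} is given by the quantum periods
\begin{equation}\label{eq:mirror}
a_1+\dots+a_i=\mu_i+\frac1\omega\int_{L_i/\omega\Z}\log\frac{\cY_-}{V_i}\,dx\qquad(0<i<N).
\end{equation}

The difference $a-b$ is $O(e^{-R/2})$ uniformly in $\hbar$, and is $\omega\Lambda$-periodic.
It is continuous in $\hbar$, and holomorphic in $b$ and in complex $z$, including $z=0$.
By the contraction principle, after increasing $R$ the map has an inverse on $\cD_R$ with the same properties.
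This is the function $\kappa(a,M)$ in Conjecture~\ref{conj}.

\subsection{The spectral determinant}

Let $\cH$ be the form domain of $O_0$.
The entire functions with Gaussian decay in horizontal strips form a core.
Indeed, $e^{-\theta x^2}e^{-\theta p^2}f\to f$ in $\cH$ as $\theta\downarrow0$, because commuting an exponential of $x$ or $p$ through these factors only shifts their arguments.

\begin{Lemma}\label{lem:det}
The determinant $\Xi$ is well defined, entire in $\kappa$, analytic in $M$, and jointly continuous in $(\kappa,M,\hbar)$.
For positive $\kappa$, let $G$ be the reproducing kernel of $\cH$ with the inner product given by $O_\kappa$.
Then any variation $\delta$ of $\kappa$ satisfies $\delta\log\Xi=\int_\R\delta W(x)\,G(x,x)\,dx$.
\end{Lemma}

\begin{proof}
Take $\kappa\ge0$, a unit vector $f\in\cH$, and $f_y(x)=f(x)e^{-(x-y)^2}$.
Then $\|f_y\|\le CW(y)^{-1/2}$ and $\|e^{|p|/2}f_y\|\le C$. For $0<\theta<1$, H\"older's inequality gives
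\[
|f(y)|\le C_\theta\|e^{\theta|p|/2}f_y\|\le C_\theta W(y)^{(\theta-1)/2}.
\]
Thus $G(y,y)\le C_\theta W(y)^{\theta-1}$.
For $V\ge0$ the form $\int V|f|^2$ has trace $\int V(x)G(x,x)\,dx$ on $\cH$.
This is finite when $V$ is the sum of the exponentials in $W$ with $0<i<N$.
All the claims follow, except continuity in $\hbar$.

The form $O_0$ is increasing in $\hbar$, and is continuous in $\hbar$ on a common core.
By monotone convergence of forms~\cite{Sim}, $O_0^{-1}$ is strongly continuous.
The trace-class operators $V^{1/2}O_0^{-1}V^{1/2}$ are thus monotone and weakly continuous, hence continuous in trace norm.
\end{proof}

\section{Formal solutions of the Baxter equation}\label{sec:formal}

In this section we work with formal series in $z$.
The parameter $h$ is either generic in $\Cx$ or equal to $i\hbar$ with $\hbar/2\pi$ irrational.

\subsection{Construction of the solutions}

\begin{Proposition}\label{prop:Q}
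There are series $\nu_\pm=1+\sum_{n\ge1}z^n\nu_{\pm,n}(x)$ with the following properties.
\begin{enumerate}
\item[\textup{(i)}] $\nu_{\pm,n}$ is rational in $e^x$ and bounded at $\pm\infty$. Its poles are simple and lie at lattice points with $1\le\mp k\le n$.
\item[\textup{(ii)}] $\nu_-(\pm\infty)=\nu_+(\mp\infty)=\exp(\pm\frac14\partial_M\cF)$.
\item[\textup{(iii)}] For $\kappa=\kappa(a,M)$, the functions $Q_\pm=E_\pm\nu_\pm$ satisfy
\begin{equation}\label{eq:baxter}
Q(x+h)+Q(x-h)=W(x)Q(x).
\end{equation}
\item[\textup{(iv)}] The matrix $\Phi(x)=\left(\begin{smallmatrix}Q_+(x)&Q_-(x)\\Q_+(x+h)&Q_-(x+h)\end{smallmatrix}\right)$ has determinant $1$.
\end{enumerate}
\end{Proposition}

\begin{proof}
Define $\nu_\pm(x\mp h)=\lim_{\eps_2\to0}\langle\Pi(x)\rangle$ at $\eps_1=\mp h$.
The product $\Pi_\lambda$ telescopes in the $\eps_2$-direction, which gives (i).
Since $\Pi_\lambda(\pm\infty)=e^{\mp\eps_2|\lambda|/2}$, we get the values of $\nu_-$ in (ii), and also $\nu_+(+\infty)\nu_+(-\infty)=1$.

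By Lemmas~\ref{lem:pleth} and~\ref{lem:qq}, the series
\[
W^\pm(x)=W_0(x)\frac{\nu_\pm(x\mp h)}{\nu_\pm(x)}+\frac{\nu_\pm(x\pm h)}{W_0(x\pm h)\,\nu_\pm(x)}
\]
have no poles.
As $m<N$, the quotient $W^\pm/W_0$ tends to $1$ at both ends, so $W^\pm$ has the form~\eqref{eq:O}.
By~\eqref{eq:E}, $Q_\pm$ solves~\eqref{eq:baxter} with potential $W^\pm$. Hence $\nabla\det\Phi=(W^--W^+)Q_+Q_-$, where
\begin{equation}\label{eq:wronski}
\det\Phi=\nu_+(x)\nu_-(x+h)-\frac{\nu_+(x+h)\nu_-(x)}{W_0(x)W_0(x+h)} .
\end{equation}
The residues of $\nabla\det\Phi$ sum to zero along each row.
The lowest-order term of $(W^--W^+)Q_+Q_-$ vanishes at $\pm\infty$ and can only have simple poles with $k=0$, so it is zero.
Thus $W^+=W^-$.

The coefficients of $\det\Phi$ are now $h$-periodic and rational in $e^x$, hence constant.
The product of its values at $\pm\infty$ is $1$, which proves (iv) and the rest of (ii).
Finally, $W_0(x)\nu_\pm(x\mp h)/\nu_\pm(x)$ satisfies the recursion defining $\cY_\pm$, so the two agree.
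Thus $\log(\cY_-/W_0)$ has mean zero on each $L_i$, which is~\eqref{eq:mirror}.
\end{proof}

Since $W^+=W^-$, complex conjugation shows that $\kappa$ is real when $a$ is.
We also note that
\begin{equation}\label{eq:cf}
\cY_\pm(x)=W_0(x)\frac{\nu_\pm(x\mp h)}{\nu_\pm(x)},\qquad Q_+Q_-=\frac1{\cY_++\cY_--W} .
\end{equation}

On a row with $\pm j>0$, the function $Q_\pm$ has at most simple poles and $Q_\mp$ is regular.
The residues of the first and the values of the second solve the same three-term recursion in $k$.
Their Wronskian is the residue of $\det\Phi$, which is zero. Therefore
\begin{equation}\label{eq:row}
\Res_{x_{\alpha,j,k}}Q_\pm=r_{\alpha,j}\,Q_\mp(x_{\alpha,j,k})\qquad(\pm j>0,\ k\in\Z),
\end{equation}
where, on taking $k=0$,
\[
r_{\alpha,j}=\zeta_\alpha^{\pm1}\Res_{x_{\alpha,j,0}}\rho^{\pm1},\qquad\zeta_\alpha=\frac{\nu_+}{\nu_-}(a_\alpha+\pi i).
\]
The last identity in~\eqref{eq:E} gives, for $j>0$,
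\begin{equation}\label{eq:r}
r_{\alpha,\frac12}\,r_{\alpha,-\frac12}=\frac1{P'(a_\alpha)^2},\qquad r_{\alpha,\pm(j+1)}=\frac{r_{\alpha,\pm j}}{P\bigl(a_\alpha\pm(j+\frac12)\omega\bigr)^2}.
\end{equation}

\subsection{Variation of the parameters}

Let $\delta$ be a constant vector field in $(a,M)$, and put $g=\delta W\,Q_+Q_-$ and $\cN=\Phi^{-1}\delta\Phi$.
The coefficient of $z^n$ in $g$ is rational in $e^x$, with at most simple poles, all with $|k|\le n$.
Differentiating~\eqref{eq:baxter} gives
\begin{equation}\label{eq:N}
\nabla\cN=\delta W\begin{pmatrix}-Q_+Q_-&-Q_-^2\\Q_+^2&Q_+Q_-\end{pmatrix}.
\end{equation}

\begin{Lemma}\label{lem:res}
Write $\Res_{\alpha,k}$ for the residue at $x_{\alpha,1/2,k}$. Then
\begin{equation}\label{eq:moments}
\sum_k\Res_{\alpha,k}g=-\delta a_\alpha,\qquad\sum_{\alpha,k}k\Res_{\alpha,k}g=-\tfrac12\,\delta\partial_M\cF .
\end{equation}
If $\delta M=0$, then $\delta\cF=-\sum_\alpha\delta a_\alpha\log\zeta_\alpha$.
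\end{Lemma}

\begin{proof}
For a rational function $f$ of $e^x$ that is bounded at both ends, the residues in one period add up to $f(+\infty)-f(-\infty)$.
Write $\cN_{22}=\delta\log E_-(x+h)+\eta$, so that
\[
\eta=\nu_+(x)\,\delta\nu_-(x+h)-\frac{\nu_+(x+h)\,(\delta\nu_--\nu_-\delta\log W_0)(x)}{W_0(x)W_0(x+h)} .
\]
Then $\eta(\pm\infty)=\pm\frac14\delta\partial_M\cF$, and $g=\delta\log W_0+\nabla\eta$ by~\eqref{eq:N}.
This proves~\eqref{eq:moments}.

The last claim is a form of the Yang--Yang identity of~\cite{KT}.
Put $l_+=\log\nu_+(x)$, $l_-=\log\nu_-(x+h)$ and $U=\log\bigl(W_0(x)W_0(x+h)\bigr)$.
The poles of $l_+$ have $k<0$ and those of $l_-$ have $k\ge0$.
By~\eqref{eq:wronski}, $l=l_++l_-$ is a function of $\tilde l-U$, where $\tilde l=l_+(x+h)+l_-(x-h)$.
Thus $dl\wedge d\tilde l=dl\wedge dU$, with $d$ the differential in $(a,M)$.

Apply $\Res_+=\sum_{\alpha,\,k\ge0}\Res_{\alpha,k}$.
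In $dl\wedge d\tilde l$, the term quadratic in $l_+$ has no poles with $k\ge0$.
The term quadratic in $l_-$ has no other poles and vanishes at $\pm\infty$.
The two mixed terms cancel after a shift by $h$.
So the form $\varpi=\Res_+(l\,dU)$ is closed.

Its $dM$-component is $2\Res_+l_-=\partial_M\cF$.
Next, $-\partial_{a_\alpha}U$ has residue $1$ at $x_{\alpha,1/2,0}$ and at $x_{\alpha,1/2,-1}$, and $l_-\partial_{a_\alpha}U$ has equal limits at $\pm\infty$.
The $da_\alpha$-component is therefore
\[
-l_+(x_{\alpha,1/2,0})+l_-(x_{\alpha,1/2,-1})=-\log\zeta_\alpha .
\]
The closed form $\varpi-d\cF$ has no $dM$-component, so it is independent of $M$.
Being $O(z)$, it vanishes.
\end{proof}

\subsection{The Nekrasov--Shatashvili term}

Let $a$ be real with $a_1>\dots>a_N$, and let $\hbar$ be Diophantine.
Call a lattice point \emph{misplaced} if its imaginary part and $j$ have opposite signs.
We integrate along a contour $\gamma$ which passes below all rows with $j>0$ and above all rows with $j<0$. That is, we set
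\[
\int_\gamma f=\int_\R f\,dx+2\pi i\sum_{\text{misplaced}}\operatorname{sgn}(j)\Res_{x_{\alpha,j,k}}f .
\]
Put $\varphi=\log(Q_+/Q_-)$, and split the grand potential as
\[
J=J_0+\log\tilde Z,\qquad\tilde Z=Z\Bigl(\frac{2\pi a}\hbar,\,(-1)^{N+m}e^{-4\pi M/\hbar};\,\frac{4\pi^2i}\hbar,-\frac{4\pi^2i}\hbar\Bigr).
\]

\begin{Proposition}\label{prop:NS}
If $\delta M=0$, then $\frac1{2\pi i}\int_\gamma g\varphi'=\delta J_0$, order by order in $z$.
\end{Proposition}

\begin{proof}
Consider the Euler operator
\[
\cE=(x-\tfrac\omega2)\partial_x+a\cdot\partial_a+M\partial_M+\hbar\partial_\hbar .
\]
By~\eqref{eq:E} we have $\varphi(x-\omega)-\varphi(x)=2\log P(x-\frac\omega2)$, and $\cE$ annihilates the right-hand side.
It follows that $(\cE\varphi)(x+\omega)-(\cE\varphi)(x)=\omega\varphi'(x)$.
Since $g$ is $\omega$-periodic, the integrand is a total difference:
\[
\omega\,g\varphi'=\Psi(x+\omega)-\Psi(x),\qquad\Psi=g\,\cE\varphi=\delta W\,(Q_-\cE Q_+-Q_+\cE Q_-).
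\]
The operator $\cE$ fixes each $x-x_{\alpha,1/2,k}$, so $\cE\log\rho$ is regular on the rows with $j=\frac12$.
Each coefficient of $\Psi$ therefore has finitely many poles on these rows.
It also has finitely many misplaced poles, and it decays exponentially in horizontal strips.
Shifting $\gamma$ by $\omega$ crosses exactly the rows with $j=\frac12$, so $\int_\gamma g\varphi'=-\sum_{\alpha,k}\Res_{\alpha,k}\Psi$.

On these rows $\cE Q_+$ has a simple pole with residue $(\cE-1)\Res_{\alpha,k}Q_+$, and $\cE$ commutes with the evaluation of $Q_-$.
By~\eqref{eq:row}, $\Res_{\alpha,k}\Psi=(\cE\log r_{\alpha,1/2}-1)\Res_{\alpha,k}g$.
Using~\eqref{eq:moments} and $\sum\delta a_\alpha=0$, we obtain
\begin{equation}\label{eq:euler}
\int_\gamma g\varphi'=\sum_\alpha\delta a_\alpha\,\cE\log r_{\alpha,1/2}.
\end{equation}

It remains to evaluate the right-hand side.
By~\eqref{eq:Sser}, up to a factor independent of $\alpha$,
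\[
r_{\alpha,1/2}=\zeta_\alpha\exp\Bigl(\frac{i(4Ma_\alpha+ma_\alpha^2)}{2\hbar}-\frac{\pi ma_\alpha}\hbar\Bigr)\prod_{\alpha'\ne\alpha}\frac{\exp\bigl(i\operatorname{sgn}(a_{\alpha\alpha'})\,v(|a_{\alpha\alpha'}|)\bigr)}{2\sinh(\pi|a_{\alpha\alpha'}|/\hbar)},
\]
where
\[
v(y)=\frac{y^2}{2\hbar}-\frac{\hbar^2+4\pi^2}{12\hbar}+\sum_{w\ge1}\frac1w\Bigl(e^{-wy}\cot\frac{w\hbar}2+e^{-2\pi wy/\hbar}\cot\frac{2\pi^2w}\hbar\Bigr).
\]
Divide~\eqref{eq:euler} by $2\pi i$.
By Lemma~\ref{lem:res}, the factors $\zeta_\alpha$ contribute $\frac i{2\pi}\cE\delta\cF=\delta\frac1{2\pi}(\cE-1)(i\cF)$.
This is the variation of the terms of $J_0$ with $\beta_N>0$.
The exponentials contribute $\delta\sum(6Ma_\alpha^2+ma_\alpha^3)/12\pi\hbar$, and the hyperbolic sines contribute nothing. Finally,
\[
\frac{\cE v}{2\pi}=\partial_y\Bigl(\frac{y^3}{12\pi\hbar}+\frac{\pi y}{6\hbar}-\frac{\hbar y}{24\pi}-\frac{\cE-1}{2\pi}\sum_w\frac{e^{-wy}}{w^2}\cot\frac{w\hbar}2-\sum_w\frac{e^{-2\pi wy/\hbar}}{2w\sin^2(2\pi^2w/\hbar)}\Bigr).
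\]
At $y=a_{\alpha\alpha'}$, the expressions in brackets are the remaining terms of $J_0$.
\end{proof}

\section{Convergence of the grand potential}\label{sec:conv}

\subsection{Growth of the BPS invariants}

\begin{Proposition}\label{prop:bound}
There is a constant $C$ such that $|\Omega_\beta(iu,0)|\le C^{|\beta|}$ and $|\Omega_\beta(iu,-iu)|\le C^{|\beta|}$ for all $\beta$ and all real $u$.
\end{Proposition}

\begin{proof}
Let $\hbar/2\pi$ be irrational and $\Delta_n=\max_{1\le l\le2n}|1-q^l|^{-1}$.
All constants in this proof are independent of $\hbar$.

It suffices to bound the coefficients of $e^{-\beta\cdot t}$ in $\cF$ and in $\log Z(a,z;h,-h)$ by $C^{|\beta|}\Delta_{|\beta|}^2$.
Indeed, M\"obius inversion in $w$ then gives a bound of the same form for $\Omega_\beta(h,0)$ and $\Omega_\beta(h,-h)$.
These are trigonometric polynomials in $\hbar/2$ of degree $O(|\beta|^2)$.
By Bernstein's inequality, each exceeds half of its maximum modulus on an interval of length $1/(C|\beta|^2)$.
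Any such interval contains a point where $\Delta_{|\beta|}\le C|\beta|^3$.
By Cauchy's estimates, it is enough in turn to bound the coefficients of $z^n$ by $C^n\Delta_n^2$ on a set $\mathbb T=\{a:\Re t_i=R,\ i<N\}$ with $R$ large.

\emph{The series $\cF$.}
Take $\delta=\partial_M$.
By~\eqref{eq:cf} and \S\ref{sec:mirror}, on the lines $L_i$ the function $g$ is holomorphic and bounded for $z$ in a fixed disc.
Its coefficient $g_n$ is therefore bounded by $C^n$ on these lines.
By~\eqref{eq:moments}, $2n^2\cF_n=-\sum k\Res_{\alpha,k}g_n$.
We express $k$ through Euler's interpolation formula
\[
k+n=\sum_{l=1}^{2n}\frac{p_l(q^{k+n})}{1-q^l}\quad(|k|\le n),\qquad p_l(X)=\prod_{i=0}^{l-1}(1-Xq^{-i}).
\]
The poles of $g_n$ are simple.
So $\sum_kp_l(q^{k+n})\Res_{\alpha,k}g_n$ is the difference between the means of $p_l(-q^ne^{x-a_\alpha})g_n(x)$ on $L_{\alpha-1}$ and on $L_\alpha$.
This is at most $C^n$ for $0\le l\le2n$. Hence $|\cF_n|\le C^n\Delta_n$, which proves the first bound.

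\emph{The unrefined series.}
Put $H=\partial_h\cF-\sigma z\partial_z\cF$ and $\psi(a)=Z(a,q^\sigma z;h,-h)e^{-H(a)}$.
At $\eps_1=h$ and $\eps_2\to0$, equation~\eqref{eq:blowup} becomes
\begin{equation}\label{eq:psi}
\psi(a)+\sum_{\bn\ne0}z^{|\bn|^2/2}\,b_\bn\,e^{X_\bn}\,\psi(a+h\bn)=1,
\end{equation}
where
\[
X_\bn=H(a+h\bn)-H(a)+\bn\cdot\partial_a\cF(a)=\Bigl(\frac d{dh}-\bn\cdot\partial_a-\sigma z\partial_z\Bigr)\bigl(\cF(a+h\bn)-\cF(a)\bigr).
\]
The last difference equals
\[
\sum_{\beta_N>0}\sum_{w\ge1}\frac{\Omega_\beta(wh,0)}{w^2}\,\frac{q^{-wl}-1}{[wh]}\,e^{-w\beta\cdot t},
\]
with integers $l=l(\beta,\bn)=O(|\beta||\bn|)$.
The middle quotient is a sum of $|l|$ powers of $q^{1/2}$, up to sign, so no small denominators remain.
The first bound and Bernstein's inequality give $|X_\bn|\le C|z||\bn|^2$ on $\mathbb T$, for large $R$ and small $z$.
Also $|b_\bn|\le C^{|\bn|^2}$ on $\mathbb T$, and $\mathbb T$ is invariant under the shifts by $h\bn$.

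For $z$ in a fixed disc, the unique formal solution of~\eqref{eq:psi} is therefore a convergent Neumann series with $|\psi-1|\le\frac12$.
The coefficients of $\log\psi$ are at most $C^n$, and those of $H$ are at most $C^n\Delta_n^2$.
This proves the second bound.
\end{proof}

\subsection{Cancellation of the poles}

\begin{proof}[Proof of Theorem~\ref{thm:conv}]
Absolute convergence for Diophantine $\hbar$ follows from Proposition~\ref{prop:bound} and Bernstein's inequality.
To treat all $\hbar$ we combine the two series into one integral, in the spirit of~\cite{Hat}.
Let $e_\beta(s)$ be $1$ if $B\cdot\beta$ is odd and $\cos(\hbar s/2)$ if it is even, and put
\[
\Theta_\beta(s)=\Omega_\beta(hs,0)+e_\beta(s)\bigl(\Omega_\beta(\omega s,-\omega s)-\Omega_\beta(0,0)\bigr).
\]
By Lemma~\ref{lem:pleth}, the bracket vanishes to second order at the integers.
At $s=2\pi w/\hbar$ we have $\Theta_\beta(s)=(-1)^{w(B\cdot\beta+1)}\Omega_\beta(\omega s,-\omega s)$. Therefore
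\begin{equation}\label{eq:hairpin}
J_\beta=\frac1{8i}\oint\frac{\Theta_\beta(s)\,e^{-s\beta\cdot t}}{s\,\sin^2(\pi s)\,\sin(\hbar s/2)}\,ds,
\end{equation}
where the contour encircles the positive poles anticlockwise.
The residues at $s=w$ give the second term of~\eqref{eq:J}, and those at $s=2\pi w/\hbar$ give the third.
The integral is continuous in $\hbar>0$.

Let the contour cross the real axis at a fixed $s_0>0$ and then follow it at distance $d=|\beta|^{-2}(1+|\Im t|)^{-1}$.
On it we have $|\Theta_\beta|\le C^{|\beta|}$ and $|\sin(\hbar s/2)|\ge d/C$.
The integral of $|\sin\pi s|^{-2}$ over a piece of unit length is $O(1/d)$.
For large $R$ we obtain
\begin{equation}\label{eq:Jbound}
\sum_\beta|J_\beta|\le Ce^{-s_0R}\,(1+|\Im t|^2)\qquad\text{on }\cD_R\times I .
\end{equation}

With $k_i=n_1+\dots+n_i$, expanding the cubic polynomial gives
\begin{equation}\label{eq:gauss}
\Re\bigl(J_{\rm pol}(a+\omega\bn)-J_{\rm pol}(a)\bigr)=-\frac\pi\hbar\Re\Bigl(\sum_\alpha\vartheta_\alpha n_\alpha^2+2\sum_{i<N}t_ik_i^2\Bigr)+O(|\bn|),
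\end{equation}
where the last term is zero for real $a$.
The quadratic term is at most $-\pi R|\bn|^2/\hbar$, and dominates~\eqref{eq:Jbound} for large $R$.
Hence $\Sigma$ converges locally uniformly.
The same estimates hold for complex $M$, which gives analyticity.
\end{proof}

\section{Computation of the determinant}\label{sec:det}

Until the last step, $\hbar$ is Diophantine, $a$ ranges over a small real ball with $t_i>R$ for $i<N$, and $M$ is large.
Then $\kappa$ is positive.
Constants may depend on $\hbar$, and $\delta$ is a variation of $a$ alone.

\subsection{Summation of the formal solutions}

Let $d_n(x)$ be the minimum of $1$ and the distance from $x$ to the lattice points with $|j|+|k|\le n$.
The following is a version of Borel's monogenic functions.

\begin{Definition}
A series $f=\sum_{n\ge1}f_n$ of meromorphic functions is \emph{admissible} if on every compact set $|f_n|\le C\theta^nd_{Cn}^{-C}$ for some $C$ and some $\theta<1$, uniformly for $a$ in a complex neighbourhood.
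\end{Definition}

The lattice points with $|j|+|k|\le n$ are separated from each other, and from the lines $\R+h\Z$, by a negative power of $n$.
Cauchy's estimates thus lose only powers of $n$, which $\theta^n$ absorbs. This has three consequences.
\begin{itemize}
\item Admissible series are closed under products, shifts by $h$, $\partial_x$ and $\delta$. They converge off the lines $\Re x=a_\alpha$, and locally uniformly on $\R+h\Z$.
\item Their Laurent expansions at a lattice point converge coefficient by coefficient, and respect these operations. We use them to define poles, residues and values. In a compact set, each coefficient grows at most polynomially in $|j|+|k|$, and the principal parts decay exponentially.
\item The residue theorem holds, term by term, for rectangles with horizontal sides in $\R+h\Z$ and vertical sides off the lines $\Re x=a_\alpha$. By Cauchy's formula, an admissible series without poles extends to an entire function.
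\end{itemize}

\begin{Lemma}\label{lem:sum}
For large $M$ the following hold.
\begin{enumerate}
\item[\textup{(i)}] $Q_\pm$ are admissible, $\nu_\pm$ are bounded at $\pm\infty$, and $|r_{\alpha,j}|\le(Ce^{-4\pi M/\hbar})^{|j|}$.
\item[\textup{(ii)}] On a row with $\pm j>0$, each Taylor coefficient of $Q_\mp$ and of $\delta Q_\mp$ tends to zero as $k\to\mp\infty$.
\item[\textup{(iii)}] The expression $\int_\gamma g\varphi'$ converges absolutely and equals $2\pi i\,\delta J_0$.
\end{enumerate}
\end{Lemma}

\begin{proof}
By the Diophantine condition, an arc of length $y$ contains at most $1+Cny^{1/s}$ of the points $q,\dots,q^n$.
Integrating against $dy/y$, we obtain for all $X\in\Cx$
\begin{equation}\label{eq:prod}
\prod_{k=1}^n|1-Xq^k|\ge C^{-n}\max(1,|X|)^n\min\bigl(1,\min_{k\le n}|1-Xq^k|\bigr).
\end{equation}
The same holds with $e^{4\pi^2i/\hbar}$ in place of $q$.

To the right of $L_0$, the function $\log(\cY_\pm/W_0)$ is holomorphic in $e^{-x}$ and $z$.
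By~\eqref{eq:cf}, $\log\nu_\pm$ is obtained by dividing its coefficient of $e^{-lx}$ by $q^{\pm l}-1$ and adding $\mp\frac14\partial_M\cF$.
Hence $|\nu_{\pm,n}|\le C^n$ on $L_0+1$.
Multiplying $\nu_{\pm,n}$ by $\prod_{\alpha}\prod_{k=1}^n(1+e^{a_\alpha\mp kh-x})$ gives a polynomial in $e^{-x}$ of degree at most $Nn$, bounded by $C^n$ on a circle.
Dividing again and using~\eqref{eq:prod}, we see that $|\nu_{\pm,n}(x)|\le C^n/d$ on $\Cx$.
Here $d$ is the minimum of $1$ and the distance from $x$ to the lattice points with $1\le\mp k\le n$.
This proves the claims on $Q_\pm$ and $\nu_\pm$.
The bound on $r_{\alpha,j}$ follows from $|r_{\alpha,1/2}|\asymp e^{-2\pi M/\hbar}$, \eqref{eq:r} and~\eqref{eq:prod}.

For (ii), \eqref{eq:E} and~\eqref{eq:prod} show that the Taylor coefficients of $E_\mp$ and $\delta E_\mp$ are $O((Ce^{-M})^{|k|})$.
Those of $\nu_\mp$ and $\delta\nu_\mp$ grow at most polynomially in $k$.

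For (iii), the Laurent coefficients of $\rho'/\rho$ grow at most polynomially in $|j|+|k|$, by~\eqref{eq:E}.
The coefficient of $z^n$ in
\[
g\varphi'=\frac{\delta W}{W_0}\Bigl(\nu_+'\nu_--\nu_+\nu_-'+\nu_+\nu_-\frac{\rho'}\rho\Bigr)
\]
has $O(n^2)$ misplaced poles.
Its residues there and its norm in $L^1(\R)$ are $O(MC^n)$.
We may therefore sum Proposition~\ref{prop:NS} over $n$.
\end{proof}

\subsection{A discrete Riemann--Hilbert problem}

Label the rows by $\xi=a_\alpha+j\omega$, and write $r_\xi=r_{\alpha,j}$.
Let $\mathcal R_\pm$ be the set of rows with $\pm j>0$.
Put $\chi(x)=\frac{2\pi}\hbar(1-e^{-2\pi x/\hbar})^{-1}$, an $h$-periodic function with residue $1$ at $0$.
We look for a matrix $D(x)$ whose rows satisfy
\begin{equation}\label{eq:RH}
\begin{aligned}
D_1(x)&=(1,0)-\sum_{\xi\in\mathcal R_-}r_\xi\,\chi(x-\xi)\,D_2(\xi),\\
D_2(x)&=(0,1)-\sum_{\xi\in\mathcal R_+}r_\xi\,\chi(x-\xi)\,D_1(\xi).
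\end{aligned}
\end{equation}
This is a linear system for the values $D_1(\xi)$, $\xi\in\mathcal R_+$, and $D_2(\xi)$, $\xi\in\mathcal R_-$.
Its matrix is $1+K$, where $K_{\xi\xi'}=\chi(\xi-\xi')r_{\xi'}$ for rows of opposite signs and $K_{\xi\xi'}=0$ otherwise.

We have $|\chi(\xi-\xi')|\le C(|j|+|j'|)^s$.
By Lemma~\ref{lem:sum}, for large $M$ the operator $K$ has norm less than $\frac12$ on sequences of size $O(|j|^s)$.
Its truncations to $|j|\le n$ converge exponentially fast.
So $D$ exists and is admissible and $h$-periodic.
It is bounded at $\pm\infty$, where $\cM=D'D^{-1}$ decays exponentially.
For each truncation, $\det D$ is bounded, has no poles and equals $1$ at $-\infty$. Hence $\det D=1$.

The expansion of $\tau=\det(1+K)$ in principal minors is
\begin{equation}\label{eq:tau}
\tau=\sum_{\substack{I_\pm\subset\mathcal R_\pm\\|I_+|=|I_-|<\infty}}\ \prod_{\xi\in I_+\cup I_-}r_\xi\ \cdot\ \det\Bigl(\frac{\pi/\hbar}{\sinh(\pi(\xi-\xi')/\hbar)}\Bigr)_{\xi\in I_+,\,\xi'\in I_-}^2 .
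\end{equation}
It converges absolutely by Hadamard's inequality.
Write $\tau=\sum_{\bn\in\Lambda}\tau_\bn$, where $n_\alpha$ is the number of rows with index $\alpha$ in $I_+$ minus the number in $I_-$.

\begin{Lemma}\label{lem:tau}
We have $\tau_0=\tilde Z$. Moreover, with $f_\xi=r_\xi\,\chi(x-\xi)$,
\[
\delta\log\tau=\sum_{\xi\in\mathcal R_+}\Res_\xi\,(\cM_{12}\,\delta f_\xi)+\sum_{\xi\in\mathcal R_-}\Res_\xi\,(\cM_{21}\,\delta f_\xi).
\]
\end{Lemma}

\begin{proof}
The pairs $(I_+,I_-)$ with $\bn=0$ are the Frobenius coordinates of the $N$-tuples $\lambda$.
At the parameters of $\tilde Z$, summing along hooks gives $[\eps_1]\mathsf K=\mathsf I$, where $\mathsf I=\sum_{I_+}e^{2\pi\xi/\hbar}-\sum_{I_-}e^{2\pi\xi/\hbar}$. Thus
\[
\mathsf T_\lambda=\mathsf A\mathsf K^*+\mathsf A^*\mathsf K-\mathsf I\,\mathsf I^*,
\]
and the zero weights on the right cancel.
By Cauchy's determinant formula, the last term contributes to $Z_\lambda$ the squared determinant in~\eqref{eq:tau}, times $(-\hbar^2/4\pi^2)^{|I_+|}$.
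The remaining factors give $P(a_\alpha+l\omega)^{-2}$ for each box of $\lambda^\alpha$ on the diagonal $l\neq0$.
They give $-(4\pi^2/\hbar^2)P'(a_\alpha)^{-2}$ for each box on the main diagonal.
By~\eqref{eq:r}, the product is the corresponding term of~\eqref{eq:tau}.

It suffices to prove the second claim for the truncations and pass to the limit.
Adjoin to $\mathcal R_+$ a point $y$ with weight $r$.
The column $\chi(x-y)D(x)D(y)^{-1}\binom01$ solves~\eqref{eq:RH} with the constant terms replaced by $0$ and $\chi(x-y)$.
Indeed it has the required residues, is bounded at $+\infty$ and vanishes at $-\infty$.
Its first entry at $x=y$ is $\cM_{12}(y)$.
By the Schur complement formula, the new determinant is $\tau\,(1+r\cM_{12}(y))$.

In~\eqref{eq:tau}, the terms containing both $y$ and a given $\xi\in\mathcal R_+$ vanish to second order at $y=\xi$.
Regarding weights and positions as independent variables, we get
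\[
\partial_{r_\xi}\log\tau=\cM_{12}(\xi),\qquad\partial_\xi\log\tau=r_\xi\,\cM_{12}'(\xi).
\]
The same holds on $\mathcal R_-$ with $\cM_{21}$.
The principal part of $\delta f_\xi$ at $\xi$ is $\delta r_\xi/(x-\xi)+r_\xi\,\delta\xi/(x-\xi)^2$, so the claim follows.
\end{proof}

\subsection{The Green function}

On a row $\xi\in\mathcal R_+$ put $\Gamma=\left(\begin{smallmatrix}1&0\\f_\xi&1\end{smallmatrix}\right)$, and on a row in $\mathcal R_-$ use the transpose.
By~\eqref{eq:row} and~\eqref{eq:RH}, both $\Phi\Gamma^{-1}$ and $\Gamma D$ are regular along the row.
Therefore $\Phi D$ has no poles.
Its first row $u=(Q_+,Q_-)D$ is an entire solution of~\eqref{eq:baxter}, with $\det(u(x),u(x+h))=1$.

\begin{Lemma}\label{lem:green}
The kernel of Lemma~\ref{lem:det} satisfies $G(x,x)=\frac1{2\pi i}\det(u'(x),u(x))$.
\end{Lemma}

\begin{proof}
For real $y$ put
\[
G_y(x)=\frac{\det(u(x),u(y))}{2h\sinh(\pi(x-y)/\hbar)} .
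\]
This function is holomorphic for $|\Im x|<\hbar$.
By~\eqref{eq:growth}, $u$ is bounded for $|\Im x|\le\hbar/2$ and is $O(W^{-1/2})$ on $\R$. Hence $G_y\in\cH$.
Moreover $G_y(x+h)+G_y(x-h)+W(x)G_y(x)=0$, and $G_y(x+h)$ has residue $1/2\pi i$ at $x=y$.
For $f$ in the core, shifting contours gives
\[
\int_\R(O_\kappa f)\,G_y\,dx=\Bigl(\int_{\R-i0}-\int_{\R+i0}\Bigr)f(x)\,G_y(x+h)\,dx=f(y).
\]
So the complex conjugate of $G_y$ is the reproducing vector at $y$, and $G(y,y)=G_y(y)$.
\end{proof}

\begin{Proposition}\label{prop:var}
We have $\delta\log\Xi=\delta J_0+\delta\log\tau$.
\end{Proposition}

\begin{proof}
Since $\det D=1$ and $\cM$ is $h$-periodic, \eqref{eq:N} gives
\begin{equation}\label{eq:split}
\delta W\det(u',u)=g\varphi'-\nabla\tr(\cM\cN).
\end{equation}
In the strip $-\hbar\le\Im x\le0$, the matrix $\cN$ grows at most linearly at $\pm\infty$ by~\eqref{eq:growth}, while $\cM$ decays exponentially.
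Each row has exactly one point in this strip, with index $k=k_0$ say.
By Lemmas~\ref{lem:det} and~\ref{lem:green} and the residue theorem,
\begin{equation}\label{eq:strip}
\delta\log\Xi=\frac1{2\pi i}\int_\R g\varphi'\,dx+\sum_{\text{rows}}T_{k_0},\qquad T_k=\Res_{\xi+kh}\tr(\cM\cN).
\end{equation}
The left-hand side of~\eqref{eq:split} has no poles, so $T_k-T_{k-1}=\Res_{\xi+kh}g\varphi'$.

Let $\xi\in\mathcal R_+$.
Substituting $\Phi=(\Phi\Gamma^{-1})\Gamma$ and $D=\Gamma^{-1}(\Gamma D)$, we find that along the row
\[
\tr(\cM\cN)=\cM_{12}\,\delta f_\xi-\cN_{12}\,f_\xi'+\text{regular terms}.
\]
The first term is $h$-periodic.
The entry $\cN_{12}$ is bilinear in $Q_-$ and $\delta Q_-$, so by Lemma~\ref{lem:sum}(ii) the residue of the second term tends to zero as $k\to-\infty$. Hence
\[
T_{k_0}=\Res_\xi(\cM_{12}\,\delta f_\xi)+\sum_{k\le k_0}\Res_{\xi+kh}g\varphi' .
\]
For $\xi\in\mathcal R_-$ we let $k\to+\infty$ instead, and obtain
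\[
T_{k_0}=\Res_\xi(\cM_{21}\,\delta f_\xi)-\sum_{k>k_0}\Res_{\xi+kh}g\varphi' .
\]
The two sums run exactly over the misplaced points, so they turn $\int_\R$ in~\eqref{eq:strip} into $\int_\gamma$.
Lemmas~\ref{lem:sum}(iii) and~\ref{lem:tau} complete the proof.
\end{proof}

\subsection{Proof of the conjecture}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Proposition~\ref{prop:var}, for Diophantine $\hbar$ and large $M$ we have
\begin{equation}\label{eq:local}
\Xi=e^{A(M,\hbar)+J_0(a)}\,\tau(a)
\end{equation}
on a real ball.
For complex $a$ with real part in this ball, the bound on $r_{\alpha,j}$ in Lemma~\ref{lem:sum} changes only by a factor independent of $j$.
So both sides are holomorphic on this tube, and~\eqref{eq:local} holds there.
Since $\kappa$ is $\omega\Lambda$-periodic, we get
\begin{equation}\label{eq:shift}
\tau(a)=e^{J_0(a+\omega\bn)-J_0(a)}\,\tau(a+\omega\bn)\qquad(\bn\in\Lambda).
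\end{equation}

Choose a real $a$ for which $\bn\mapsto\bn\cdot a$ is injective on $\Lambda$, and let $M$ vary.
The weight $r_{\alpha,j}$ is $e^{\pm2iM(a_\alpha+j\omega)/\hbar}$ times a convergent power series in $z$.
The exponential in~\eqref{eq:shift} is $e^{(2i\bn\cdot a-2\pi|\bn|^2)M/\hbar}$ times such a series.
Both sides of~\eqref{eq:shift} are thus absolutely convergent sums of exponentials of $M$, and only finitely many exponents have real part above any given bound.
Such an expansion is unique.
Comparing the terms whose exponents have imaginary part $2\bn\cdot a/\hbar$, and using $\tau_0=\tilde Z$, we find
\[
e^{J_0(a)}\tau_\bn(a)=e^{J_0(a+\omega\bn)}\tau_0(a+\omega\bn)=e^{J(a+\omega\bn)} .
\]
By continuity this holds on the whole ball, and~\eqref{eq:local} becomes $\Xi=e^A\Sigma$.

Now fix a compact interval $I$ and an $R$ as in Theorem~\ref{thm:conv}.
Regard $\Xi$ as a function of $(a,M)$, and consider the identity
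\begin{equation}\label{eq:cross}
\Xi(a,M)\,\Sigma(a',M)=\Xi(a',M)\,\Sigma(a,M),\qquad(a,M),\,(a',M)\in\cD_R .
\end{equation}
For Diophantine $\hbar\in I$, we have proved it when $a$ and $a'$ lie in a real ball and $M$ is large.
Its domain is convex, and both sides are holomorphic in $a,a'$ and analytic in $M$.
It therefore holds on the whole domain.
Both sides are continuous in $\hbar$ by Lemma~\ref{lem:det}, \S\ref{sec:mirror} and Theorem~\ref{thm:conv}, so~\eqref{eq:cross} holds for every $\hbar\in I$.

Finally, fix $M$, take $a'$ real, and let its moduli $t_1,\dots,t_{N-1}$ tend to infinity.
Then $t_N\to\infty$ as well, because $m<N$.
By~\eqref{eq:Jbound} and~\eqref{eq:gauss}, $\Sigma(a',M)e^{-J(a',M)}\to1$.
Also $\Xi(a',M)>0$, since $\kappa$ is positive.
We may thus define $e^{A}=\Xi(a',M)/\Sigma(a',M)$ for one such $a'$, and~\eqref{eq:cross} is then the conjectured formula.
\end{proof}

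\end{document}
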